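# Random-Order Set Cover Below log(mn)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gupta, Kehne and Levin gave an $O(\log mn)$-competitive algorithm for online set cover with $m$ sets and $n$ elements arriving in random order. We show that this is the optimal order only when $\log m=\Theta(\log n)$. For $m\le n$ we obtain ratio $O(\sqrt{\log m\log n})$ with unrestricted computation. This is optimal when $\ln n\le\ln^3 m$, and within a factor $O(\sqrt{\log\log n})$ of optimal whenever $n\le 2^m$. For $m\ge n$ we determine the optimal ratio up to a constant factor and attain it in polynomial time. The upper bounds allow arbitrary costs, and they hold with $n$ and $m$ replaced by the maximum set size and the maximum frequency.

## 1. Introduction

There are $m$ sets with known costs $c_S>0$. An adversary fixes $n$ elements, which arrive in uniformly random order. Each arriving element reveals the sets containing it and must be covered at once. Purchases are irrevocable. As in [GKL], different elements may lie in exactly the same sets.

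An algorithm has ratio $r$ if its expected cost is at most $r\cdot\mathrm{OPT}$ on every instance. Let $\rho(m,n)$ be the best ratio of a randomized algorithm on instances with at most $m$ sets and at most $n$ elements.

### Previous results

The best known upper bound is the $O(\log mn)$ of Gupta, Kehne and Levin [GKL]. It was rederived through online convex optimization in [GMR], and it is the bound used in the recent work [HKLNP].

The paper [GKL] proves lower bounds of $\Omega(\log n)$, on instances with $m=n+1$, and $\Omega(\log m/\log\log m)$, on instances with $m\gg n$. Doron-Arad and Naor [DN] prove $\Omega(\sqrt m)$ with $n=\exp(O(m^{3/2}))$, and $\Omega(m^{1/3})$ without repeated elements.

In adversarial order, $O(\log m\log n)$ is achievable [AAABN, BN]. The best unconditional lower bound for randomized algorithms there is Levin's $\Omega(\log m\log n/(\log\log m+\log\log n))$ [Lev].

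### New results

**Theorem 1.** Let $m,n\ge2$.

**(a)** If $m\le n$, then
$$\rho(m,n)=O\big(\sqrt{\ln m\,\ln n}\big).$$
This is tight if $\ln n\le \ln^3 m$. If $3\le n\le2^m$, then $\rho(m,n)=\Omega\big(\sqrt{\ln m\ln n/\ln\ln n}\big)$.

**(b)** If $m\ge n$ and $\alpha=\ln m/\ln n$, then
$$\rho(m,n)=\Theta\Big(\min\Big\{n,\ \frac{\ln m}{\ln(1+\alpha)}\Big\}\Big).$$
As $\alpha\to\infty$, the implied constant is $1+o(1)$. The upper bounds are attained in polynomial time.

**(c)** For every $\varepsilon>0$, there is a polynomial-time algorithm with ratio $(1+\varepsilon)\ln n+O_\varepsilon(\ln m)$.

**Theorem 2.** Suppose every set has at most $\Delta$ elements and every element lies in at most $f$ sets, for known $\Delta,f\ge2$. Then all upper bounds in Theorem 1 hold with $(\Delta,f)$ in place of $(n,m)$. In these parameters, (a) is tight whenever $\ln^3\Delta\le f\le\Delta$, and (b) is tight whenever $f\ge\Delta$.

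Our lower-bound construction also removes the $\log\log$ loss from [Lev] in the following range.

**Theorem 3.** In adversarial order, with $n$ counting the elements that arrive, every randomized algorithm has ratio $\Omega(\log m\log n)$ when $\ln^2m\le n\le m$.

All lower bounds are unconditional and use unit costs.

Thus $\rho(m,n)=o(\log mn)$ whenever $\ln m/\ln n$ tends to $0$ or to $\infty$. For example, if $\ln m=\sqrt{\ln n}$, the optimal ratio is $\Theta(\ln^{3/4}n)$. When $\ln m=\Theta(\ln n)$, the old bound already has the optimal worst-case order, and Theorem 2 improves it on sparse instances.

The algorithm for (a) does not run in polynomial time. For $m=n^{o(1)}$, part (c) instead matches the leading constant of the offline greedy algorithm.

### Notation

We prove the upper bounds in terms of $(\Delta,f)$. Taking $\Delta=n$ and $f=m$ gives those of Theorem 1.

Let $u_1,\dots,u_n$ be the arrivals. Write $\mathrm{OPT}_t$ for the optimum on the first $t$ of them, and $\mathrm{LP}$ for the fractional optimum of the whole instance. Let $\kappa(u)$ be the cost of a cheapest set containing $u$, and write $x(u)=\sum_{S\ni u}x_S$. Every fractional cover $x$ satisfies $\kappa(u)\le\sum_{S\ni u}c_Sx_S$. Hence
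$$\kappa(u)\le \mathrm{LP},\qquad \sum_u\kappa(u)\le\Delta\cdot \mathrm{LP}.\tag{1}$$
The same inequalities hold for every prefix of the input.

The $O(\cdot)$ bounds in Theorem 1 do not require knowing $n$. Given a nondecreasing guarantee $r(n)$, restart the algorithm on consecutive blocks of lengths $n_i=\max\{n':r(n')\le2^i\}$. Each block is a random-order instance with optimum at most $\mathrm{OPT}$, and the ratios sum geometrically to $O(r(n))$.

## 2. The square-root upper bound

Hebbar et al. [HKLNP] combine a cover of a sample, a rounding procedure that sometimes fails, and backup purchases. We use the same three components, but buy a new cover at widely spaced random times. The main additional ingredient is a predictor whose covers each cost $O(\mathrm{OPT})$ and whose total weighted error is small.

### 2.1 Rounding with failures

The following lemma is standard [AAABN, BN].

**Lemma 4.** For every $h\ge1$ there is an online procedure such that, for every arrival order, its expected cost is at most $4h\ln(1+f)\,\mathrm{OPT}$ and it fails to cover each arrival with probability at most $e^{-2h}$.

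*Proof.* Maintain variables $y_u$, initially zero, and put
$$x_S=\frac1f\Big(\exp\Big(\sum_{u\in S}y_u/c_S\Big)-1\Big).$$
When $u$ arrives, raise $y_u$ until $x(u)\ge1$. The cost $c\cdot x$ grows at rate $\sum_{S\ni u}(x_S+1/f)\le2$.

Since $x_S\le1$ throughout, we have $\sum_{u\in S}y_u\le c_S\ln(1+f)$. Summing over an optimal cover gives $c\cdot x\le2\ln(1+f)\,\mathrm{OPT}$.

Give each set an independent exponential threshold of mean one, and buy $S$ when $2hx_S$ reaches its threshold. Then $S$ is bought with probability at most $2hx_S$, and $u$ is missed with probability $e^{-2hx(u)}\le e^{-2h}$. ∎

### 2.2 A predictor

Put $\ell=\ln(f\Delta^2)>1$.

**Lemma 5.** There are random collections of sets $H_0,H_1,\dots$, with the law of $H_t$ determined by $u_1,\dots,u_t$, such that for every arrival order
$$\mathbb E\,c(H_t)\le5\,\mathrm{OPT}_t,\qquad \sum_{t=1}^n\kappa(u_t)\Pr[H_{t-1}\text{ misses }u_t]\le8\ell\,\mathrm{OPT}.$$

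This is a weighted counterpart of choosing a uniformly random consistent cover, as in [Kor] and [GKL, §2].

*Proof.* Let $N(u)=\{S\ni u:c_S\le\Delta\kappa(u)\}$. A collection *serves* $u$ if it meets $N(u)$. Put $A_t=N(u_1)\cup\dots\cup N(u_t)$. By (1),
$$c(A_t)\le f\Delta\sum_{s\le t}\kappa(u_s)\le e^\ell\,\mathrm{OPT}_t.\tag{2}$$

Some collection $H^*$ of cost at most $2\,\mathrm{OPT}_t$ serves $u_1,\dots,u_t$. To construct it, start with an optimal cover. Each unserved element $u$ lies in a chosen set $S$ with $\kappa(u)<c_S/\Delta$. Adding a cheapest set for each such element at most doubles the cost.

Let $\pi$ be the distribution that includes each set independently with probability $p=e^{-2\ell}$. For a distribution $\mu$ on collections, let $\mu^{>s}$ be its marginal on the sets of cost greater than $s$. Define
$$D(\mu\|\nu)=\int_0^\infty \mathrm{KL}(\mu^{>s}\|\nu^{>s})\,ds.$$
This is a finite positive combination of KL divergences, one of which is $\mathrm{KL}(\mu\|\nu)$. In particular, $D(\cdot\|\pi)$ is strictly convex.

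Let $\mu_t$ be the unique minimizer of $D(\cdot\|\pi)$ among distributions supported on collections serving $u_1,\dots,u_t$. Define
$$H_t=H\cap A_t,\qquad H\sim\mu_t.$$
The union of $H^*$ with a sample from $\pi$ has a feasible law. Therefore
$$D(\mu_t\|\pi)\le c(H^*)\ln(1/p)\le4\ell\,\mathrm{OPT}_t.\tag{3}$$

*Cost.* Let $a_S=\Pr_{\mu_t}[S\in H]$, and write $\mathrm{kl}$ for the divergence between Bernoulli distributions. Since $\pi$ is a product measure,
$$\sum_Sc_S\,\mathrm{kl}(a_S\|p)\le D(\mu_t\|\pi).$$
The variational formula for KL divergence gives
$$\mathrm{kl}(a\|p)\ge \ell a-\ln(1-p+pe^\ell)\ge\ell a-e^{-\ell}.$$
Multiply by $c_S$, sum over $S\in A_t$, and apply (2) and (3). This gives $\ell\,\mathbb E\,c(H_t)\le(4\ell+1)\mathrm{OPT}_t$, which proves the first claim.

*Errors.* The right derivative at zero of $\eta\mapsto D((1-\eta)\mu_{t-1}+\eta\mu_t\|\pi)$ is
$$D(\mu_t\|\pi)-D(\mu_{t-1}\|\pi)-D(\mu_t\|\mu_{t-1}).$$
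It is nonnegative, because $\mu_t$ is feasible for the problem that $\mu_{t-1}$ minimizes. This is Csiszár's Pythagorean argument [Csi].

Let $\epsilon_t$ be the probability that $H\sim\mu_{t-1}$ does not serve $u_t$. For $s<\kappa(u_t)$, this event depends only on sets of cost greater than $s$. It has probability zero under $\mu_t$. By data processing,
$$D(\mu_t\|\mu_{t-1})\ge\kappa(u_t)\ln\frac1{1-\epsilon_t}\ge\kappa(u_t)\epsilon_t.$$
Telescoping and using (3), we get $\sum_t\kappa(u_t)\epsilon_t\le4\ell\,\mathrm{OPT}$.

It remains to account for the sets discarded from $H$. Under $\mu_{t-1}$, the sets outside $A_{t-1}$ are distributed as in $\pi$, independently of $H\cap A_{t-1}$. Indeed, resampling them in this way preserves feasibility and increases no term of $D$, and the minimizer is unique.

These outside sets serve $u_t$ with probability at most $fp\le1/2$. Hence $\epsilon_t\ge\frac12\Pr[H_{t-1}\text{ misses }u_t]$, which proves the second claim. ∎

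### 2.3 The algorithm

Fix an integer $h\ge1$ and put $M=2^h$. For each $j\ge0$, independently choose $\tau_j$ uniformly from
$$I_j=\{M^j,\dots,2M^j-1\}.$$
These intervals are disjoint. When $u_t$ arrives:

1. If $t=\tau_j$ for some $j$, buy a fresh sample of $H_{t-1}$.
2. Give $u_t$ to the procedure of Lemma 4 and buy what it buys. That procedure runs on every element and uses its own randomness.
3. If $u_t$ is still uncovered, buy a cheapest set containing it.

**Cost of step 1.** By (1) and the random order,
$$\mathbb E\,\mathrm{OPT}_t\le\min\{1,t\Delta/n\}\,\mathrm{OPT}.$$
So the expected cost of step 1 is at most
$$5\,\mathrm{OPT}\sum_{j:M^j\le n}\min\{1,2M^j\Delta/n\}\le5\Big(3+\frac{\log_2(2\Delta)}h\Big)\mathrm{OPT}.$$
Here at most $1+\log_M(2\Delta)$ terms equal one, and the remaining terms sum to at most two.

**Cost of step 2.** By Lemma 4, this is at most $4h\ln(1+f)\,\mathrm{OPT}$.

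**Cost of step 3.** The first arrival costs at most $\mathrm{OPT}$. Define
$$g_\tau=\mathbb E\big[\kappa(u_\tau)\mathbf 1\{H_{\tau-1}\text{ misses }u_\tau\}\big].$$
Lemma 5 gives $\sum_\tau g_\tau\le8\ell\,\mathrm{OPT}$.

Suppose $2M^j\le t<2M^{j+1}$ and $\tau\in I_j$. Conditional on $u_1,\dots,u_{\tau-1}$ and $H_{\tau-1}$, the elements $u_t$ and $u_\tau$ have the same distribution. Conditional on the whole order and all choices in step 1, step 2 misses $u_t$ with probability at most $e^{-2h}$. Thus the expected cost of step 3 at time $t$ is at most
$$e^{-2h}M^{-j}\sum_{\tau\in I_j}g_\tau.$$
Each $j$ accounts for fewer than $2M^{j+1}$ times $t$. The total over $t\ge2$ is therefore at most
$$2Me^{-2h}\cdot8\ell\,\mathrm{OPT}\le16\ell e^{-h}\,\mathrm{OPT}.$$

Adding the three costs and using $e^{-h}\le1/h$, we obtain ratio
$$O\Big(h\ln f+\frac{\ln\Delta}{h}\Big).$$
For $f\le\Delta$, take $h=\lceil\sqrt{\ln\Delta/\ln f}\,\rceil$. This proves the upper bound in part (a). ∎

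## 3. Polynomial-time upper bounds

We modify LearnOrCover [GKL] so that it learns only from elements whose fractional coverage is below a threshold, as in Littlestone's Winnow [Lit]. The learning and sampling rates can then be tuned separately. All bounds in this section hold against $\mathrm{LP}$.

Fix parameters $\theta,\delta,L,\lambda>0$, and start with $x=0$. An element $u$ is *light* if currently $x(u)<\theta$. A *step* is the arrival of an uncovered element $u$. In a step, let $\beta$ be the fractional optimum of all elements seen so far, including $u$, and do the following.

1. Buy each set $S$ independently with probability $\min\{1,\lambda\kappa(u)x_S/\beta\}$. Also buy a cheapest set containing $u$.
2. If $u$ is light, then for every $S\ni u$ set
$$x_S\leftarrow x_S+L\frac{\kappa(u)}{c_S}(x_S+\delta),$$
and afterwards divide $x$ by $Z=\max\{1,(c\cdot x)/\beta\}$.

Since $\beta$ never decreases, $c\cdot x\le\beta$ holds whenever we sample. Let $K$ be the sum of $\kappa(u)$ over all steps, and $K_{\rm light}$ the sum over light steps. The expected cost is at most $(1+\lambda)\mathbb EK$.

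**Lemma 6 (learning).** Let $\gamma>1$, and suppose that
$$g:=\ln(1+L)-\gamma L(\theta+f\delta)>0.$$
Then always $K_{\rm light}\le A\cdot\mathrm{LP}$, where
$$A=\frac{\gamma}{\gamma-1}\cdot\frac{\ln\big((1+L)(1+\theta/\delta)\big)}{g}.$$

*Proof.* A coordinate increases only when it is below $\theta$. Hence always
$$\delta\le x_S+\delta\le(1+L)(\theta+\delta).$$

Fix $B$ and consider the consecutive steps with $\beta\in(B/\gamma,B]$. Some fractional cover $x^*$ of cost at most $B$ covers all their elements. Put
$$\Psi=\sum_Sc_Sx_S^*\ln(x_S+\delta).$$
Its total increase over these steps is at most $B\ln((1+L)(1+\theta/\delta))$.

Consider a light step among them. Since $\ln(1+La)\ge a\ln(1+L)$ for $a\in[0,1]$, the multiplicative update raises $\Psi$ by at least $\kappa(u)\ln(1+L)$.

The update raises $c\cdot x$ by at most $L\kappa(u)(\theta+f\delta)$. So the division lowers $\Psi$ by at most
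$$B\ln Z\le B\cdot\frac{L\kappa(u)(\theta+f\delta)}{\beta}\le\gamma L\kappa(u)(\theta+f\delta).$$
The net gain is at least $g\kappa(u)$. Summing over $B=\mathrm{LP},\mathrm{LP}/\gamma,\mathrm{LP}/\gamma^2,\dots$ proves the lemma. ∎

**Lemma 7 (covering).**
$$\mathbb EK\le\Big(\frac{1+\ln\Delta}{\lambda\theta}+2\Big)\mathrm{LP}+e^{\lambda\theta}\,\mathbb EK_{\rm light}.$$

*Proof.* Let $V$ be the set of currently uncovered elements, and let $W=\sum_{v\in V}\kappa(v)$. Steps taken once $W\le\mathrm{LP}$ contribute at most $\mathrm{LP}$ to $K$.

Put $w_0=e^{-\lambda\theta}\mathrm{LP}$. Define $\varphi(w)=\ln w$ for $w\ge w_0$, and extend $\varphi$ to $[0,w_0]$ by its tangent line at $w_0$. This function is increasing and concave. By (1), the total decrease of $\varphi(W)$ is at most $\ln\Delta+\lambda\theta+1$.

Condition on a history with $W>\mathrm{LP}$. The element $u$ of the next step is uniform in $V$. Let $q$ be the fraction of $W$ contributed by light elements. Given $u$, put
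$$s=\lambda\theta\kappa(u)/\mathrm{LP}\le\lambda\theta.$$
Since $\beta\le\mathrm{LP}$, each element that is not light survives the sampling with probability at most $e^{-s}$. The new value $W'$ therefore satisfies
$$\mathbb E[W'\mid u]\le We^{-s}\big(1+q(e^s-1)\big).$$
The right side is at least $w_0$, so Jensen's inequality gives
$$\mathbb E[\varphi(W)-\varphi(W')\mid u]\ge s-q(e^s-1)\ge s-e^{\lambda\theta}qs.$$

Because $u$ is uniform in $V$, we have $q\,\mathbb E\kappa(u)=\mathbb E[\kappa(u)\mathbf 1\{u\text{ light}\}]$. The expected decrease of $\varphi(W)$ in this step is thus at least
$$\frac{\lambda\theta}{\mathrm{LP}}\ \mathbb E\big[\kappa(u)-e^{\lambda\theta}\kappa(u)\mathbf 1\{u\text{ light}\}\big].$$
Summing over the steps with $W>\mathrm{LP}$ proves the lemma. ∎

Together, the lemmas bound the ratio by
$$(1+\lambda)\Big(\frac{1+\ln\Delta}{\lambda\theta}+2+e^{\lambda\theta}A\Big).\tag{4}$$

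**Upper bound in (b).** Let $\alpha=\ln f/\ln\Delta\ge1$. Choose $\lambda=1/\gamma$, $\theta=1/(4\gamma L)$ and $\delta=\theta/f$. Then (4) equals
$$\Big(1+\frac1\gamma\Big)\left(4\gamma^2L(1+\ln\Delta)+2+e^{1/(4\gamma^2L)}\frac{\gamma}{\gamma-1}\cdot\frac{\ln(1+L)+\ln(1+f)}{\ln(1+L)-1/2}\right).$$

- For $\gamma=2$ and $L=\sqrt\alpha$, this is $O(\ln f/\ln(1+\alpha))$, since $L\ln\Delta=(\ln f)/\sqrt\alpha$.
- As $\alpha\to\infty$, take $\gamma=\ln\alpha$ and $L=\alpha/\ln^4\alpha$. The first inner term is $O(\ln f/\ln^2\alpha)$, and the whole expression is $(1+o(1))\ln f/\ln\alpha$.

By (1), buying only a cheapest set for each uncovered element has ratio at most $\Delta$. Use whichever algorithm has the better guarantee. ∎

**Proof of (c).** For $0<\varepsilon<1/4$, choose
$$L=\varepsilon,\quad\gamma=1+\varepsilon,\quad\theta=1-3\varepsilon,\quad\delta=\varepsilon/f,\quad\lambda=1/\varepsilon.$$
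Then $g\ge\varepsilon-\varepsilon^2/2-\varepsilon(1+\varepsilon)(1-2\varepsilon)\ge\varepsilon^2/2$. So (4) is at most
$$\frac{1+\varepsilon}{1-3\varepsilon}\ln\Delta+O_\varepsilon(\ln f).$$
Rescaling $\varepsilon$ finishes the proof. ∎

## 4. Lower bounds for few sets

A *batch algorithm* receives batches of elements in a fixed order. It sees each batch in full before it must cover that batch.

Call a distribution over unit-cost instances *$(T,s)$-hard* if its instances consist of $T$ nonempty batches of at most $s$ elements each, and there is a number $k$ such that:

- always $\mathrm{OPT}\le k$;
- every deterministic batch algorithm has expected cost at least $Tk/32$.

By averaging, the last bound also holds for randomized batch algorithms.

### 4.1 From batches to random order

We use geometric duplication, as in [GKL] and [DN]. Each batch needs to arrive on time only with constant probability, so the duplication factor does not depend on $T$.

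**Lemma 8.** A $(T,s)$-hard distribution gives a random-order lower bound of $T/64$ on instances with at most $(64s^2+1)^T$ elements. The number of sets and the maximum frequency are unchanged.

*Proof.* Pad every batch to size $s$ by repeating elements. Put $M=64s^2+1$, and replace each element of batch $t$ by $M^{T-t}$ copies. There are at most $M^T$ copies in total.

Given a random-order algorithm $\mathcal A$, build a batch algorithm as follows. Choose a uniform order of the copy indices in advance. When batch $t$ is revealed, continue simulating $\mathcal A$ through the longest prefix containing only copies from batches $1,\dots,t$. Buy what $\mathcal A$ buys. If batch $t$ is not yet covered, also buy an optimal cover of it, at cost at most $k$.

Later batches have at most $sM^{T-t}/(M-1)$ copies altogether. So a given element of batch $t$ has no copy in the simulated prefix with probability at most $s/(M-1)$. The extra purchase is therefore needed with probability at most $s^2/(M-1)=1/64$.

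It follows that $Tk/32\le\mathbb E\,\mathrm{cost}(\mathcal A)+Tk/64$. On some instance, $\mathcal A$ thus has expected cost at least $(T/64)\,\mathrm{OPT}$. ∎

### 4.2 A hypercube construction

**Lemma 9.** Let $h,b$ be positive integers with $(h+b)^2\le b2^b$. There is an $(hb,\,2^{2h-1})$-hard distribution with $2^{h+3b}$ sets and frequency at most $2^{3b}$.

We use random two-colorings to test whether two labels agree, in the spirit of [LY]. We use a slowly revealed string to make old purchases expire, as in [Kor, Lev]. Testing agreement along successive hypercube directions, one bit at a time, produces $h$ expensive batches for each revealed bit of that string.

*Proof.* Put $T=hb$ and $k=2^h$.

**Sets.** The sets are the triples
$$(v,y,z)\in\{0,1\}^h\times\{0,1\}^{2b}\times\{0,1\}^b.$$
Such a set is *located at* the hypercube vertex $v$.

Independently choose a uniform string $z^*\in\{0,1\}^b$ and uniform permutations $\pi_{i,0},\pi_{i,1}$ of $\{0,1\}^{2b}$ for $i\in[h]$. Define
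$$\nu_i(v,y)=\pi_{i,v_i}\circ\dots\circ\pi_{1,v_1}(y).$$

**Batches.** Write $t=(i-1)b+j$ with $i\in[h]$ and $j\in[b]$. We call this the $j$th batch of *level* $i$. In this batch:

- a set $(v,y,z)$ is *live* if $z$ and $z^*$ agree on their first $\lceil t/h\rceil$ bits;
- the *bucket* of $(v,y)$, and of each set $(v,y,z)$, is the string formed by the first $b+j$ bits of $\nu_i(v,y)$.

Draw $2^h$ fresh independent uniform functions $\chi:\{0,1\}^{b+j}\to\{0,1\}$. For each such $\chi$ and each hypercube edge $E$ in direction $i$, create one element. It lies in exactly the live sets $(v,y,z)$ with
$$v\in E\quad\text{and}\quad\chi(\mathrm{bucket}(v,y))=v_i.$$

Each batch has $2^{2h-1}$ elements. For a given element, each of the $2^{2b}$ values of $\nu_i$ is accepted at exactly one endpoint. So the frequency is at most $2^{3b}$.

**The optimum.** For each $v$, choose $y_v$ so that $\nu_h(v,y_v)$ is the zero string. The endpoints $v,v'$ of an edge in direction $i$ agree in all coordinates after $i$. Hence $\nu_i(v,y_v)=\nu_i(v',y_{v'})$, and the two pairs share a bucket throughout level $i$. Its color equals either $v_i$ or $v_i'$. The $k$ sets $(v,y_v,z^*)$ therefore cover every element.

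**Old purchases.** Fix a deterministic batch algorithm, and let $C$ be its expected cost. A *test* is a pair $(t,E)$, where $E$ is an edge in the direction used by batch $t$. There are $Tk/2$ tests, and the edges tested in one batch are disjoint.

The *stock* of $(t,E)$ consists of the sets that were bought before batch $t$, are located on $E$, and are live in batch $t$. The test has a *collision* if its stock contains two sets at opposite endpoints with the same bucket.

Batches up to $s$ depend on only the first $\lceil s/h\rceil$ bits of $z^*$. A set bought in batch $s$ is therefore live in batch $t>s$ with conditional probability at most $2^{-\lfloor(t-s)/h\rfloor}$. Summing over $t$ gives
$$\mathbb E\sum_{\text{all tests}}|\mathrm{stock}|\le2hC.\tag{5}$$
The first batches of the levels are spaced $b$ apart, and $\sum_{a\ge0}2^{-\lfloor ab/h\rfloor}\le2\lceil h/b\rceil$. Hence also
$$\mathbb E\sum_{\text{tests with }j=1}|\mathrm{stock}|\le\frac{2(h+b)}b\,C.\tag{6}$$

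Every test belongs to at least one of the following four classes. We bound the expected size of each.

**Class 1: the stock has more than $h$ sets.** By (5), the expected number of these tests is at most $2C$.

**Class 2: the stock has at most $h$ sets and no collision.** Condition on the stock and its buckets. No bucket contains stock from both endpoints. A fresh $\chi$ therefore produces an element missed by the whole stock with probability at least $2^{-h}$.

With probability at least $1-(1-2^{-h})^{2^h}>1/2$, one of the $2^h$ functions does so. The algorithm must then buy a set on $E$ in this batch. The expected number of tests in this class is thus at most $2C$.

**Class 3: the same edge had stock larger than $h+b$ in the first batch of this level.** Each such first test accounts for $b$ tests. By (6), their expected number is at most $2C$.

**Class 4: there is a collision, and the test is not in Class 3.** Fix a level $i$ and an edge $E$ in direction $i$. Condition on $z^*$ and all randomness of earlier levels. This determines the first stock of $E$ in level $i$. Suppose that this stock has size at most $h+b$.

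Let $Y_j$ be the set of pairs $(v,y)$ represented in the stock in the $j$th batch of the level. Define
$$\Phi_j=|Y_j|-\#\{\text{buckets met by }Y_j\text{ in that batch}\}\ge0.$$
Two distinct members of $Y_1$ share a bucket with probability at most $2^{-b-1}$. Since $\Phi_1$ is at most the number of such coincidences,
$$\mathbb E\Phi_1\le(h+b)^2\,2^{-b-2}\le b/4.$$

If there is a collision at $j<b$, select the lexicographically first colliding pair. Let $\sigma_j$ indicate that its two members have different buckets at $j+1$. If there is no collision, put $\sigma_j=0$.

Conditional on a collision, $\sigma_j=1$ with probability $1/2$. To see this, flip bit $b+j+1$ in every output of $\pi_{i,1}$. This preserves the distribution and all batches through the current one, and it toggles $\sigma_j$.

Let $p_j$ be the number of sets bought on $E$ in the $j$th batch of the level. Refining the buckets lowers the potential by at least $\sigma_j$. Removing a pair cannot raise it, and adding a pair raises it by at most one. Thus
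$$\Phi_{j+1}\le\Phi_j-\sigma_j+p_j,$$
and so
$$\sum_{j<b}\sigma_j+\Phi_b\le\Phi_1+\sum_jp_j.$$
A collision at $j=b$ implies $\Phi_b\ge1$. The expected number of collisions on $E$ in this level is therefore at most $b/2+2\,\mathbb E\sum_jp_j$.

Summing over the $hk/2$ choices of level and edge bounds the expected size of Class 4 by $Tk/4+2C$.

**Conclusion.** Adding the four bounds gives $Tk/2\le Tk/4+8C$. Hence $C\ge Tk/32$. ∎

### 4.3 Consequences

Lemmas 8 and 9 give a random-order lower bound of $hb/64$ with

- $2^{h+3b}$ sets,
- frequency at most $2^{3b}$, and
- at most $(2^{4h+4}+1)^{hb}\le2^{9h^2b}$ elements.

The hypothesis $(h+b)^2\le b2^b$ holds whenever $b\ge4$ and $h^2\le2^b$. In particular, it holds when $b\ge4$ and $h\le b$. We may assume below that the parameters are large, since every ratio is at least one.

**Tightness in Theorem 1(a).** For $m\le n$, take
$$b=\Big\lfloor\frac{\log_2m}9\Big\rfloor,\qquad h=\min\Big\{b,\Big\lfloor\sqrt{\frac{\log_2n}{9b}}\Big\rfloor\Big\}\ge1.$$
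The instances have at most $m$ sets and $n$ elements. The lower bound is $\Omega(\min\{\ln^2m,\sqrt{\ln m\ln n}\})$, which is $\Omega(\sqrt{\ln m\ln n})$ when $\ln n\le\ln^3m$. ∎

**Tightness of (a) in Theorem 2.** For $\ln^3\Delta\le f\le\Delta$, take
$$b=\Big\lfloor\min\Big\{\frac{\log_2f}3,\frac{\log_2\Delta}9\Big\}\Big\rfloor,\qquad h=\Big\lfloor\sqrt{\frac{\log_2\Delta}{9b}}\Big\rfloor\ge1.$$
Then $b=\Theta(\ln f)$ and $2^b\ge\frac12\ln\Delta\ge h^2$. The instances have frequency at most $f$ and at most $\Delta$ elements. The lower bound is $\Omega(\sqrt{\ln f\ln\Delta})$. ∎

**Proof of Theorem 3.** Use Lemma 9 directly, with $b=\lfloor(\log_2m)/4\rfloor$ and $h=\lfloor(\log_2n)/8\rfloor\le b$. There are at most $m$ sets. Since $b\le\ln m\le\sqrt n$, the number of elements is $hb2^{2h-1}\le b2^{3h}\le n$.

An adversarial-order online algorithm is a special case of a batch algorithm. Its ratio is therefore at least $hb/32=\Omega(\log m\log n)$. ∎

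### 4.4 The range up to $n=2^m$

The next construction and its analysis are due to Levin [Lev, §§3–4]. We recall the argument to verify that it applies to batch algorithms.

**Lemma 10.** For integers $d\ge2$ and $q\ge1$, there is a $(qd,4^d)$-hard distribution with $(1024d^2)^q$ sets.

*Proof.* We use Levin's coloring lemma [Lev, §3]. It says that the complete binary tree with $2d$ levels can be colored with $512d^2$ colors so that every subtree containing the root and having $s\le d^2$ vertices uses at least $s/2$ colors.

The sets are tuples $(a_1,\dots,a_q,z)$, where each $a_j$ is a color and $z\in\{0,1\}^q$. Choose $z^*$ uniformly. In stage $j\in[q]$, a set is live if $z$ agrees with $z^*$ on the first $j$ bits.

Each stage uses a fresh uniform root-to-leaf path $v_1,\dots,v_{2d}$ and has $d$ batches. Its $i$th batch has one element for each subtree $F$ rooted at $v_i$ with fewer than $d$ vertices, including the empty subtree. There are at most $4^d$ such subtrees.

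Let $\partial F$ consist of the children of vertices of $F$ that lie outside $F$, with $\partial\emptyset=\{v_i\}$. The element for $F$ lies in the live sets whose $a_j$ is the color of a vertex in $\partial F$. The path meets every $\partial F$. Thus $2d$ sets, carrying $z^*$ and the path colors of all stages, cover everything.

During stage $j$, mark a vertex if its color is the coordinate $a_j$ of an owned live set. After batch $i$, there is a marked $d$-vertex subtree $F_i$ rooted at $v_i$. Otherwise, the maximal marked subtree rooted there would give an uncovered element.

In expectation, at least $d/2$ vertices of $F_i$ lie outside the full subtree rooted at $v_{i+1}$. These parts are disjoint for different $i$. So $\bigcup_iF_i$ is a subtree containing the root, with at most $d^2$ vertices and expected size at least $d^2/2$.

By the coloring property, the algorithm owns at least $d^2/4$ live sets in expectation at the end of each stage. Each purchased set is counted in at most $1+\frac12+\frac14+\dots=2$ stages in expectation. The expected cost is therefore at least $qd^2/8\ge(qd)(2d)/32$. ∎

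For large $n$ with $m\le n\le2^m$, choose
$$q=\Big\lfloor\frac{\ln m}{\ln\log_2n}\Big\rfloor\ge1,\qquad d=\Big\lfloor\sqrt{\frac{\log_2n}{1024q}}\Big\rfloor\ge2.$$
Lemmas 8 and 10 give instances with at most $(\log_2n)^q\le m$ sets and at most $2^{8qd^2}\le n$ elements. The lower bound is
$$\frac{qd}{64}=\Omega\Big(\sqrt{\frac{\ln m\ln n}{\ln\ln n}}\Big).$$
This completes the proof of Theorem 1(a). ∎

## 5. The lower bound for many sets

The next lemma interpolates between the two lower bounds of [GKL].

**Lemma 11.** Let $P\ge1$ and $1\le r<q$ be integers. There is a random-order lower bound of $rP(1-r/q)^2$ with $q^{rP}$ sets and $r(q^P-1)/(q-1)$ elements.

*Proof.* The sets are the matrices in $[q]^{P\times r}$. Choose a hidden matrix $w$ uniformly. An element of *type* $(j,i)$ lies in the matrices that agree with $w$ on rows $1,\dots,j-1$ and on entry $(j,i)$. Create $q^{P-j}$ elements of each type $(j,i)$. The set $w$ covers everything, so $\mathrm{OPT}=1$.

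By averaging, we may assume that the algorithm is deterministic. By postponing purchases, we may also assume that it buys exactly one set at each uncovered arrival and nothing otherwise.

Call type $(j,i)$ *timely* if its first element precedes all elements from rows after $j$. This has probability at least
$$\frac1{1+r/(q-1)}\ge1-\frac rq.$$

Fix an order in which $(j,i)$ is timely, and fix all entries of $w$ except $w_{j,i}$. The history before the first element of this type does not depend on $w_{j,i}$.

At that moment, the algorithm owns at most $r$ matrices agreeing with $w$ on rows $1,\dots,j-1$. Indeed, the first such matrix covers all types from those rows. Every later purchase is caused by one of the other $r-1$ types in row $j$, and each type causes at most one purchase.

The new element is therefore already covered with probability at most $r/q$. Summing over the $rP$ types proves the lemma. ∎

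Now let $m\ge n$ and $\alpha=\ln m/\ln n$. Choose
$$q=\lceil4\alpha(1+\ln\alpha)\rceil,\qquad P=\max\Big\{1,\Big\lfloor\frac{\ln n}{\ln q}\Big\rfloor\Big\},\qquad r=\min\Big\{n,\Big\lfloor\frac{\ln m}{P\ln q}\Big\rfloor\Big\}.$$
We have $\ln q=\Theta(\ln(1+\alpha))$. If $r=0$, the claimed lower bound is $O(1)$ and holds trivially, so assume $r\ge1$.

There are at most $m$ sets. Since $P\ge\ln n/(2\ln q)$,
$$\frac{\ln m}{P\ln q}\le2\alpha,\qquad\text{and hence}\qquad\frac rq\le\frac1{2(1+\ln\alpha)}.$$
There are two cases.

- If $q\le n$, there are at most $q^P\le n$ elements. Also $\alpha\le\ln m/(P\ln q)\le n$, so $rP\ge\max\{\frac12,1-\frac1\alpha\}\ln m/\ln q$.
- If $q>n$, then $P=1$. There are $r\le n$ elements, and $rP=\min\{n,\lfloor\ln m/\ln q\rfloor\}$.

In both cases, Lemma 11 gives $\Omega(\min\{n,\ln m/\ln(1+\alpha)\})$.

As $\alpha\to\infty$, we have $r/q\to0$, $\ln q\sim\ln(1+\alpha)$ and $\ln m/\ln q\to\infty$. The constant in the lower bound therefore tends to one. This completes the proof of Theorem 1(b).

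Taking $m=f$ and $n=\Delta$ gives the remaining lower bound in Theorem 2. ∎
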